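\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\crb}{\mathcal{V}}
\newcommand{\bcrb}{\overline{\mathcal{V}}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\ad}{ad}

\title{Regularity of infinitesimal CR automorphisms of degenerate CR structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every infinitesimal CR automorphism with distributional coefficients of an abstract smooth CR manifold is smooth near each point where the manifold is essentially finite and of finite type. Neither local integrability of the coefficients nor microlocal extension is assumed. The proof rests on a maximum principle for the singular support. We also show that CR-regularity in the theorem of F\"urd\"os and Lamel can be replaced by the existence of a nonflat multiplier in dimension three, and in no other CR dimension and codimension. As an application of the method, we prove a $C^\infty$ version of the Baouendi--Jacobowitz--Treves theorem for CR diffeomorphisms.
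\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

By a theorem of Baouendi, Jacobowitz and Treves \cite{BJT}, a smooth CR diffeomorphism between essentially finite real-analytic generic submanifolds is real-analytic as soon as it extends to a wedge. For manifolds which are only smooth, the regularity theorems we know of require more. They concern strictly pseudoconvex hypersurfaces \cite{Fe,NWY}, pseudoconvex hypersurfaces of finite D'Angelo type \cite{BC} or finitely nondegenerate manifolds \cite{La,BX}, or they give smoothness on a dense open subset only \cite{LM}.

The study of this question for the symmetries of abstract CR structures was begun by F\"urd\"os and Lamel \cite{FL}. They attached to the structure an ideal of multipliers, and proved that a locally integrable infinitesimal CR automorphism which extends microlocally to a wedge is smooth if the structure is \emph{CR-regular}. This means that some multiplier is a power of a defining function of a real hypersurface (see Remark~\ref{rem:def} on this reading of their definition). F\"urd\"os \cite{Fu} passed to Denjoy--Carleman classes and allowed monomials in real coordinates. Lamel and Braun Rodrigues \cite{LB} treated involutive structures with degeneracies of normal crossing type, and derived microlocal extension from a condition on the Levi form. The last step in \cite{FL,Fu} is a division by real coordinate functions. It is not available even for $\imag w=|z|^4$, whose multipliers are the multiples of $z$.

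In this paper we prove regularity under essential finiteness, and remove the assumptions on the automorphism at points of finite type. Let $(M,\crb)$ be a smooth abstract CR manifold of CR dimension $n\ge1$ and CR codimension $d\ge 1$, and put $m=2n+d$, $N=n+d$. Sections of $T'M=\crb^\perp$ are called holomorphic forms, and sections of its real subbundle $T^0M$ characteristic forms. As in \cite{FL}, an \emph{infinitesimal CR automorphism} is a real vector field $X$ with distributional coefficients such that
\begin{equation}\label{e:cr}
L\,\omega(X)=(\Lie_L\omega)(X)
\end{equation}
for all CR vector fields $L$ and holomorphic forms $\omega$. We denote by $E_\ell$ the module spanned by the Lie derivatives of order at most $\ell$ of characteristic forms along CR vector fields, and put $E=\bigcup E_\ell$. The \emph{multipliers} are the elements of the ideal $\mathcal S=\bigwedge^N E$. We call $\lambda X$ smooth if $\lambda\,\omega(X)$ is smooth for all holomorphic forms $\omega$.

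\begin{definition}
We say that $X$ \emph{extends microlocally} if for every $q$ there is a closed convex cone in $T^0_qM\setminus\{0\}$ which contains the fibers over $q$ of all the sets $\WF(\omega(X))$, $\omega$ a holomorphic form.
\end{definition}

The structure is of \emph{finite type} at $p$ if the sections of $\crb+\bcrb$ and their iterated brackets span $\C T_pM$. Essential finiteness depends only on Taylor series, so it makes sense for abstract structures; we recall it in Section~\ref{sec:prelim}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M,\crb)$ be essentially finite at $p$, and let $X$ be an infinitesimal CR automorphism near $p$. If $M$ is of finite type at $p$, or if $X$ extends microlocally, then $X$ is smooth near $p$.
\end{theorem}

One of the two alternatives is needed, as the fields $g(t)\partial_t$ on $S^3\times\R$ show. The theorem has two ingredients. The first says that, at points of finite type, the multiplier theorem \cite[Theorem~1]{FL} holds without microlocal extension.

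\begin{theorem}\label{thm:type}
Let $M$ be of finite type at $p$, and let $X$ be an infinitesimal CR automorphism. Then, on a neighbourhood of $p$, $\omega(X)$ is smooth for all $\omega\in E$, and $\lambda X$ is smooth for all $\lambda\in\mathcal S$.
\end{theorem}

The second takes the place of division and requires no nondegeneracy. An \emph{exterior conormal} of a closed set $K$ at $q\in K$ is a covector $d\psi(q)$, where $\psi$ is smooth and real and $\psi\le\psi(q)$ on $K$ near $q$.

\begin{theorem}\label{thm:sing}
Let $X$ be an infinitesimal CR automorphism such that $\theta(X)$ is smooth for all characteristic forms $\theta$, and let $K$ be its singular support. For each $q\in K$ there is a nonzero vector in $\bcrb_q$ which is annihilated by $E$ and by all exterior conormals of $K$ at $q$. Moreover,
\begin{enumerate}
\item[(a)] $M$ is not essentially finite at any point of $K$;
\item[(b)] if $n=1$, every point of $K$ lies on a complex curve contained in $K$.
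\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:all}
Every infinitesimal CR automorphism is smooth near $p$ in each of the following cases:
\begin{enumerate}
\item[(a)] $d=1$ and $M$ is essentially finite at $p$;
\item[(b)] $n=1$ and $M$ is of finite type at $p$;
\item[(c)] $M\subset\C^N$ is generic and minimal at $p$, and either $M$ is essentially finite at $p$ or $n=1$.
\end{enumerate}
\end{corollary}

Part (c) applies for instance to $\imag w=e^{-1/|z|^2}$ in $\C^2$, where all multipliers are flat at $0$. We do not know whether, for abstract structures, finite type can be weakened to minimality in Theorems~\ref{thm:main} and~\ref{thm:type}.

We next turn to points which need not be essentially finite. The case $\lambda_1=\lambda_2=1$ of part (b) below contains the main theorem of \cite{FL}.

\begin{theorem}\label{thm:div}
Let $X$ be a locally integrable infinitesimal CR automorphism which extends microlocally. Then $X$ is smooth near $p$ in each of the following cases:
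\begin{enumerate}
\item[(a)] $\dim M=3$ and some multiplier is not flat at $p$;
\item[(b)] near $p$ there are multipliers $\mu\lambda_1$ and $\mu\lambda_2$, where $\lambda_1,\lambda_2$ are smooth functions with relatively prime Taylor series at $p$, and $\mu$ is a finite product of real functions with nonvanishing differentials.
\end{enumerate}
If $\mu=1$ in \textup{(b)}, local integrability is not needed.
\end{theorem}

It is natural to hope that a nonflat multiplier always suffices. This fails in all remaining dimensions, even for fields with any given number of derivatives.

\begin{theorem}\label{thm:ex}
Let $(n,d)\ne(1,1)$ and $l\geq 1$. There are a real-algebraic generic submanifold $M\subset\C^N$ of CR dimension $n$, with a multiplier which is not flat at $0\in M$, and an infinitesimal CR automorphism of class $C^l$ which extends microlocally and is not smooth near $0$. If $d=1$, then $M$ is pseudoconvex and of finite type.
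\end{theorem}

Finally, the proof of Theorem~\ref{thm:sing} also applies to diffeomorphisms, and gives a smooth counterpart of \cite{BJT}. We do not claim that our value of $k$ is optimal.

\begin{theorem}\label{thm:maps}
Let $M,M'\subset\C^N$ be smooth generic submanifolds, with $M$ minimal at $p$. Suppose that $M$ is essentially finite at $p$, or that $n=1$. Then there is an integer $k$, depending only on $(M,p)$, such that every CR diffeomorphism of class $C^k$ from a neighbourhood of $p$ onto an open subset of $M'$ is smooth near $p$. For hypersurfaces in $\C^2$ one can take $k=6$.
\end{theorem}

Section~\ref{sec:prelim} contains the formal and geometric preliminaries. Sections~\ref{sec:type}, \ref{sec:weights} and~\ref{sec:division} supply the analytic tools: a regularity criterion at points of finite type, weighted estimates, and a division theorem. We prove Theorems~\ref{thm:main}--\ref{thm:sing} in Section~\ref{sec:proof} and the other positive results in Section~\ref{sec:further}. The examples are in Section~\ref{sec:examples}.

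\section{Preliminaries}\label{sec:prelim}

All our statements are local, and we regard $M$ as an open subset of $\R^m$. Let $L_1,\dots,L_n$ be a basis of $\crb$, and let $T_1,\dots,T_d$ be real vector fields completing the $L_j,\bar L_j$ to a frame. Let $\theta^a,\omega^j$ be the basis of $T'M$ dual to $T_a,\bar L_j$, and write $\Lie_k=\Lie_{L_k}$. We identify a section $V$ of $\C TM/\crb$ with the column formed by the $\theta^a(V)$ and $\omega^j(V)$. A real vector field is smooth if and only if its column is, and \eqref{e:cr} takes the form
\begin{equation}\label{e:system}
L_kX=B_kX,\qquad k=1,\dots,n,
\end{equation}
with smooth matrices $B_k$. The following lemma is essentially \cite[Theorem~1]{FL}.

\begin{lemma}\label{lem:FL}
If $X$ extends microlocally, the $\theta^a(X)$ are smooth. If the $\theta^a(X)$ are smooth, so are $\omega(X)$ and $\lambda X$ for all $\omega\in E$ and $\lambda\in\mathcal S$.
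\end{lemma}

\begin{proof}
The wavefront set of the real distribution $\theta^a(X)$ is symmetric, while a convex cone without the origin contains no opposite vectors. The second claim follows from \eqref{e:cr} and Cramer's rule.
\end{proof}

In the embedded case we use Tumanov's theorem in the following form \cite{Tu,BCT,BER}. If a generic submanifold $M\subset\C^N$ is minimal at $p$, then all CR distributions on a given neighbourhood of $p$ extend holomorphically to a common wedge. Hence, over each $q$ near $p$, their wavefront sets lie in one closed convex cone in $T^0_qM\setminus\{0\}$.

We now recall essential finiteness. Choose coordinates $(\zeta,s)\in\C^n\times\R^d$ such that $\crb_p$ is spanned by the $\partial/\partial\bar\zeta_j$, and normalize the $L_j$ by $L_j\bar\zeta_k=\delta_{jk}$. Then they commute. For $q$ near $p$ and a Taylor series $g$ at $q$, the series
\[
\Pi_qg=\sum_\alpha\frac{(\bar\zeta(q)-\bar\zeta)^\alpha}{\alpha!}L^\alpha g
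\]
is annihilated by every $L_j$. Put $z=\Pi_q(\zeta-\zeta(q))$, $w=\Pi_q(s-s(q))$ and $Z=(z,w)$. Then $(Z,\bar z)$ are formal coordinates at $q$, in which $\crb$ is spanned by the $\partial/\partial\bar z_j$. Thus
\[
\bar w=\sum_\alpha\Theta_\alpha(Z)\bar z^\alpha,\qquad \Theta_\alpha\in\C[[Z]]^d,
\]
and each coefficient of $\Theta_\alpha$ depends smoothly on $q$. This is the equation of a formal generic submanifold of $\C^N$, which is unique up to formal biholomorphism. Let $J^\ell_q\subset\C[[Z]]$ be the ideal generated by the components of $\Theta_\alpha-\Theta_\alpha(0)$, $|\alpha|\le\ell$. The structure is \emph{essentially finite} at $q$ if some $J_q^\ell$ has finite codimension. For embedded manifolds this is the usual notion \cite{BER}.

\begin{definition}\label{def:concave}
Let $\ell\ge1$. A point $q$ is \emph{$\ell$-null} if there is a smooth section $Y$ of $\bcrb$ with $Y(q)\neq0$ and $Y^j(\omega(Y))(q)=0$ for all $j\ge0$ and $\omega\in E_\ell$. A closed set $K$ is \emph{$\ell$-concave at} $q\in K$ if some nonzero vector in $\bcrb_q$ is annihilated by $E_\ell$ and by all exterior conormals of $K$ at $q$. It is \emph{$\ell$-concave} if this holds at all its points.
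\end{definition}

\begin{lemma}\label{lem:formal}
If $M$ is essentially finite at $p$, then for some $\ell\ge 1$ there are no $\ell$-null points near $p$.
\end{lemma}

\begin{proof}
Let $J_p^\ell$ have codimension $\nu$, and let $\mathfrak m$ be the maximal ideal of $\C[[Z]]$. By semicontinuity of rank, $J_q^\ell+\mathfrak m^{\nu+1}$ has codimension at most $\nu$ for $q$ near $p$. Hence $J_q^\ell+\mathfrak m^i=J_q^\ell+\mathfrak m^{i+1}$ for some $i\le\nu$, and $\mathfrak m^i\subset J_q^\ell$ by Nakayama's lemma.

The components of
\[
\vartheta=\sum_\alpha\bar z^\alpha\,d\Theta_\alpha=d\bar w-\sum_j\frac{\partial\bar w}{\partial\bar z_j}\,d\bar z_j
\]
annihilate both $\crb$ and $\bcrb$. So the components of the Lie derivatives $\vartheta_\beta=\sum_\alpha(\partial_{\bar z}^\beta\bar z^\alpha)\,d\Theta_\alpha$, $|\beta|\le\ell$, are combinations of forms in $E_\ell$ with formal coefficients.

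Suppose that $q$ is $\ell$-null, and consider the homomorphism $\gamma(g)=\sum_j (Y^jg)(q)\,t^j/j!$ into $\C[[t]]$. It satisfies $\gamma(Yg)=\gamma(g)'$. Since $Y\bar z=0$, we have $\gamma(\bar z)=0$, and therefore
\[
0=\gamma(\vartheta_\beta(Y))=\beta!\,\gamma(\Theta_\beta)',\qquad|\beta|\le\ell .
\]
Thus $\gamma$ vanishes on $J_q^\ell\supset\mathfrak m^i$, so that $\gamma(Z)=0$. This gives $Y(q)\in\crb_q\cap\bcrb_q=\{0\}$, a contradiction.
\end{proof}

The idea of cutting down a null space by the differentials of functions vanishing on a set goes back to the work of Kohn \cite{Ko} and Catlin \cite{Ca}. Part (a) of the next lemma is close to the construction of the Levi core by Dall'Ara and Mongodi \cite{DM}.

\begin{lemma}\label{lem:concave}
Let $K$ be $\ell$-concave.
\begin{enumerate}
\item[(a)] The $\ell$-null points are dense in $K$.
\item[(b)] If $n=1$, every point of $K$ lies on a complex curve contained in $K$.
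\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $O$ be an open set meeting $K$. For $x\in K\cap O$, let $D_x\subset\bcrb_x$ be the common kernel of $E_\ell$ and of the differentials of all smooth functions vanishing on $K$ near $x$. If such a function is real, its differential is an exterior conormal. Hence $D_x\ne\{0\}$.

Choose $q\in K\cap O$ with $r=\dim D_q$ minimal, and choose $n-r$ of the above forms which cut out $D_q$. Near $q$ they define a subbundle of $\bcrb$ of rank $r$. At $x\in K$ its fiber contains $D_x$, so by minimality it equals $D_x$. Let $Y$ be a nonvanishing section of this subbundle. Near $q$, the functions $\omega(Y)$, $\omega\in E_\ell$, vanish on $K$, and $Yg$ vanishes on $K$ whenever $g$ does. Thus $q$ is $\ell$-null.

(b) Write $L_1=U_1+iU_2$ with real vector fields $U_1,U_2$. All exterior conormals of $K$ annihilate $U_1$ and $U_2$. By Bony's theorem (\cite{Bo1}, \cite[Theorem~8.5.11]{Ho}), this implies that their local flows preserve $K$. Since $E_1$ annihilates $\bar L_1$ on $K$, the bracket $[U_1,U_2]$ lies in the plane field spanned by $U_1,U_2$ at all points of $K$. So the flow of $U_1$ preserves this plane field along its trajectories in $K$. Consequently, for $q\in K$, the map $(a,b)\mapsto e^{aU_1}e^{bU_2}q$ parametrizes an integral surface, that is, a complex curve, contained in $K$.
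\end{proof}

\section{Regularity at points of finite type}\label{sec:type}

In this section $M$ is of finite type at $p$, and $Y_1,\dots,Y_{2n}$ denote the fields $L_j,\bar L_j$. The following criterion belongs to the circle of ideas of maximal hypoellipticity \cite{HN}. We derive it from the estimates of Rothschild and Stein \cite{RS}.

\begin{proposition}\label{prop:separate}
Let $f$ be a distribution near $p$. Suppose that there is a $\sigma\in\R$ such that $Y_i^kf\in H^\sigma_{\rm loc}$ for all $i$ and all $k\ge 0$. Then $f$ is smooth near $p$.
\end{proposition}

Choose a neighbourhood $U$ of $p$ on which the brackets of length at most $r$ span. Let $\W_\nu$ be the $C^\infty(U)$-span of the words of length at most $\nu$ in the $Y_i$. Then $\W_\nu\W_{\nu'}\subset\W_{\nu+\nu'}$, and every vector field belongs to $\W_r$.

\begin{lemma}\label{lem:words}
For every $k\ge1$ and all sufficiently large $\nu$ we have
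$\W_\nu\subset\W_{\nu-1}+\sum_i\W_{\nu-k}Y_i^k$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the free nilpotent complex Lie algebra of step $r$ on generators $y_1,\dots,y_{2n}$, and let $\mathfrak U$ be its enveloping algebra. We claim that the graded module $\mathfrak M=\mathfrak U/\sum_i\mathfrak U y_i^k$ is finite dimensional. The argument is standard in representation theory, cf.\ \cite[Chapter~3]{Kac}.

Since $\ad y_i$ is locally nilpotent on $\mathfrak U$ and $y_i^k$ annihilates the generator of $\mathfrak M$, each $y_i$ acts locally nilpotently on $\mathfrak M$. Let $\mathfrak s\subset\mathfrak g$ be the span of all elements which act locally nilpotently. On $\mathfrak M$ we have $e^{ty_i}ye^{-ty_i}=e^{t\ad y_i}y$. So $\mathfrak s$ is invariant under $e^{t\ad y_i}$, and hence under $\ad y_i$. It follows that $\mathfrak s=\mathfrak g$. Thus $\mathfrak g$ has a basis of locally nilpotent elements, and the Poincar\'e--Birkhoff--Witt theorem gives the claim.

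The homogeneous part of $\mathfrak M$ of degree $\nu$ therefore vanishes for large $\nu$. In the free associative algebra, every word of length $\nu$ is then a linear combination of words of length $\nu$ ending in some $y_i^k$ and of products $acb$, where $c$ is a bracket of length $r+1$ and $a,b$ are words of total length $\nu-r-1$. Substitute $Y_i$ for $y_i$. Then $c$ becomes a vector field, so it lies in $\W_r$, and $acb\in\W_{\nu-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:separate}]
Shrink $U$ and regard it as a subset of a torus. Extend the real and imaginary parts of the $L_j$, and add real fields vanishing on $U$, so as to obtain a finite family $U_i$ which satisfies the bracket condition on the whole torus. Put $\Lambda=1+\sum U_i^*U_i$. For $j\in\mathbb Z$, let $S^j$ be the completion of $C^\infty$ in the norm $\|\Lambda^{j/2}g\|_{L^2}$.

For $j\ge0$ let $N_j(g)$ be the sum of the $L^2$ norms of all words of length at most $j$ in the $U_i$ applied to $g$. By \cite[Theorem~16]{RS} we have $N_{j+2}(g)\le C(N_j(\sum U_i^2g)+N_0(g))$. Induction, starting from $j=0,1$, shows that $N_j$ is equivalent to the norm of $S^j$. From this and by duality, the $U_i$ map $S^j$ to $S^{j-1}$, and smooth functions map $S^j$ to itself, for every $j\in\mathbb Z$. The bracket condition gives $\bigcap S^j=C^\infty$ and $\bigcup S^j=\mathcal D'$. Also, $\Lambda g\in S^j$ implies $g\in S^{j+2}$.

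Choose $j_0$ such that $Y_i^kf\in S^{j_0}_{\rm loc}(U)$ for all $i,k$. Suppose that $f\in S^j_{\rm loc}(U)$ for some $j\ge j_0$, and let $\chi\in C_c^\infty(U)$. Take $k=j+1-j_0$ and $\nu$ large. The operator $\Lambda^\nu\chi$ belongs to $\W_{2\nu}$, so Lemma~\ref{lem:words} gives
\[
\Lambda^\nu(\chi f)\in\W_{2\nu-1}f+\sum_i\W_{2\nu-k}Y_i^kf\subset S_{\rm loc}^{j+1-2\nu}(U).
\]
The left hand side has compact support in $U$, and hence $\chi f\in S^{j+1}$. By induction $f$ is smooth on $U$.
\end{proof}

\section{Weighted estimates}\label{sec:weights}

Fix $\ell\ge1$. For a real function $\phi$ we write $\|g\|_\tau=\|e^{\tau\phi}g\|_{L^2}$. We call $\phi$ a \emph{Carleman weight} on $U$ if there are a finite set $\Omega\subset E_\ell$ and a constant $C$ such that
\begin{equation}\label{e:carleman}
\tau\|V\|_\tau^2\le C\sum_k\|L_kV\|_\tau^2+C\sum_{\omega\in\Omega}\Bigl(\|\nabla(\omega(V))\|_\tau^2+\tau\|\omega(V)\|_\tau^2\Bigr)
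\end{equation}
for all large $\tau$ and all $V\in C^1_c(U,\C^N)$. This property is preserved if we add a constant to $\phi$ or multiply $\phi$ by a positive constant.

\begin{proposition}\label{prop:carleman}
Suppose that the closed set $K$ is not $\ell$-concave at $q\in K$. Then there are a ball $U$ centered at $q$ and a real $\phi\in C_c^\infty(\R^m)$ with
\[
\phi(q)=0,\qquad \phi(x)\le-|x-q|^2\quad\text{for }x\in K\cap\overline U,
\]
such that every smooth real function sufficiently close to $\phi$ in $C^2(\overline U)$ is a Carleman weight on $U$.
\end{proposition}

\begin{proof}
We use the integration by parts of Morrey, Kohn and H\"ormander. By density we may assume $V$ smooth. Put $v_j=\omega^j(V)$ and $Y=\sum v_j\bar L_j$. For any holomorphic form $\omega$,
\begin{equation}\label{e:horizontal}
\omega(Y)=\omega(V)-\sum_a\omega(T_a)\,\theta^a(V).
\end{equation}
Let $\phi$ be arbitrary for the moment, and put
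\[
u=e^{\tau\phi}v,\qquad P_k=L_k-\tau L_k\phi,\qquad Q_j=-P_j^*=\bar L_j+\tau\bar L_j\phi+e_j,
\]
where the functions $e_j$ do not depend on $\tau$ or $\phi$. Then
\[
0\le\Bigl\|\sum_jQ_ju_j\Bigr\|^2=\sum_{j,k}\langle P_ku_j,P_ju_k\rangle-\sum_{j,k}\langle[P_k,Q_j]u_j,u_k\rangle ,
\]
and $[P_k,Q_j]=[L_k,\bar L_j]+\tau(L_k\bar L_j\phi+\bar L_jL_k\phi)+L_ke_j$. With the Hermitian form
\[
\mathcal H_\phi(v)=\sum_{j,k}(L_k\bar L_j\phi+\bar L_jL_k\phi)\,v_j\bar v_k
\]
we obtain
\[
\tau\int\mathcal H_\phi(u)\le\sum_k\|L_kv\|_\tau^2+\Bigl|\sum_{j,k}\langle[L_k,\bar L_j]u_j,u_k\rangle\Bigr|+C\|u\|^2 .
\]

Expand $[L_k,\bar L_j]$ in the frame. In the terms containing $L_i$, write $L_i=P_i+\tau L_i\phi$. In those containing $\bar L_i$, write $\bar L_i=-P_i^*-\tau\bar L_i\phi-e_i$ and move $P_i^*$ to the other side. The coefficient of $T_a$ is $c^a_{kj}=-(\Lie_k\theta^a)(\bar L_j)$, so that
\[
\sum_jc^a_{kj}T_au_j=-e^{\tau\phi}\,T_a\bigl((\Lie_k\theta^a)(Y)\bigr)+O\bigl((1+\tau|d\phi|)|u|\bigr).
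\]
Hence there are constants $C_0,C$, depending only on the frame, such that
\begin{equation}\label{e:basic}
\tau\int\bigl(\mathcal H_\phi(u)-C_0|d\phi|\,|u|^2\bigr)\le C\Bigl(\sum_k\|L_kv\|_\tau^2+\sum_{a,k}\bigl\|\nabla\bigl((\Lie_k\theta^a)(Y)\bigr)\bigr\|_\tau^2+\|v\|_\tau^2\Bigr).
\end{equation}

By hypothesis there are finitely many real functions $\psi_i$, with $\psi_i\le0=\psi_i(q)$ on $K$ near $q$, and a finite set $\Omega\subset E_\ell$, such that the $d\psi_i$ and the forms in $\Omega$ have no common nonzero null vector in $\bcrb_q$. We add all $\theta^a$ and $\Lie_k\theta^a$ to $\Omega$. Near $q$ put
\[
\phi=\sum_i(\psi_i+R\psi_i^2)-|x-q|^2 .
\]
The differential $d\phi(q)$ does not depend on $R$. So, at $q$, the form
\begin{equation}\label{e:form}
\mathcal H_\phi(v)-C_0|d\phi|\,|v|^2+R\sum_{\omega\in\Omega}|\omega(Y)|^2
\end{equation}
is the sum of a form independent of $R$ and of $R\bigl(4\sum|Y\psi_i|^2+\sum|\omega(Y)|^2\bigr)$. Fix $R$ so that it is positive definite. On a small closed ball $\overline U$ it remains so, also after a $C^2$-small change of $\phi$. We may assume that $|\psi_i|\le1/R$ on $\overline U$, which gives $\phi\le-|x-q|^2$ on $K\cap\overline U$. Now \eqref{e:carleman} follows from \eqref{e:basic}, the positivity of \eqref{e:form}, and \eqref{e:horizontal}, after absorbing the term $C\|V\|_\tau^2$.
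\end{proof}

We shall apply \eqref{e:carleman} with $\tau$ proportional to the logarithm of the frequency. This amounts to working in Sobolev spaces of variable order, a familiar device in the propagation of singularities; compare \cite{DH}.

Let $1=\sum_{j\ge0}\Delta_j$ be a Littlewood--Paley decomposition, with $\Delta_j$ supported in $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. Put $\Sigma_i=\sum_{j\le i}\Delta_j$, and let $\pi_bG=\sum_{i\ge3}(\Sigma_{i-3}b)\Delta_iG$ be the paraproduct. We recall three standard facts about a distribution $g$ in some Sobolev space on $\R^m$. If $g\in H^t$ near a compact set, then $\Delta_jg$ and $2^{-j}\nabla\Delta_jg$ are $O(2^{-jt})$ in $L^2$ of that set. If $\Delta_jg=O(2^{-jt})$ in $L^2$ of an open set, then $g\in H^{t'}_{\rm loc}$ there for all $t'<t$. Finally, $bg-\pi_bg\in\bigcap_t H^t$ for $b\in C_c^\infty$.

Let $G$ be a compactly supported distribution with values in $\C^N$, and let $\Phi$ be a smooth real function which is bounded together with its gradient. We put
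\[
\|g\|_{(j)}=\|2^{j\Phi}g\|_{L^2},\qquad I_j=\|\Delta_jG\|_{(j)},\qquad \tilde I_j=1+\sum_{|i-j|\le3}I_i .
\]

\begin{lemma}\label{lem:comm}
Let $b\in C^1$ be bounded together with its gradient. Then $r_j=b\Delta_jG-\Delta_j\pi_bG$ satisfies
\[
2^j\|r_j\|_{(j)}+\|\nabla r_j\|_{(j)}\le C\tilde I_j .
\]
If $b\in C_c^\infty$, the same holds for $r_j=b\Delta_jG-\Delta_j(bG)$. If $L$ is a smooth compactly supported vector field, then $\|[L,\Delta_j]G\|_{(j)}\le C\tilde I_j$.
\end{lemma}

\begin{proof}
For large $j$, comparison of the Fourier supports gives
\[
r_j=\sum_{|i-j|\le3}\bigl((b-\Sigma_{i-3}b)\Delta_j+[\Sigma_{i-3}b,\Delta_j]\bigr)\Delta_iG .
\]
We have $|b-\Sigma_{i-3}b|\le C2^{-i}$ and $|\nabla\Sigma_{i-3}b|\le C$. So the kernel $k(x,y)$ of the operator in parentheses satisfies
\[
2^j|k|+|\nabla_xk|+|\nabla_yk|\le C_\nu2^{jm}(1+2^j|x-y|)^{-\nu}\quad\text{for all }\nu .
\]
Since $|\Phi(x)-\Phi(y)|\le C\min(1,|x-y|)$ and $2^{j\min(1,t)}\le1+2^jt$ for $t\geq 0$, we also have
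\[
2^{j(\Phi(x)-\Phi(y))}\le(1+2^j|x-y|)^{C}.
\]
The norms $\|\cdot\|_{(i)}$ and $\|\cdot\|_{(j)}$ are uniformly equivalent for $|i-j|\le 3$, and Schur's test gives the first claim. The second follows because $bG-\pi_bG\in\bigcap_t H^t$. For the third, use the same decomposition with $\partial G$ in place of $G$, and the bound for $\nabla_yk$.
\end{proof}

\begin{proposition}\label{prop:gain}
Let $B'\Subset B$ be balls, and let $\Phi$ be a Carleman weight on $B$, with set of forms $\Omega$. Let $V_j=\mathsf M\Delta_jG$, where $\mathsf M$ is an invertible matrix of class $C^1$ near $\overline B$. Assume that
\begin{enumerate}
\item[(i)] for each $x\notin B'$ there is a $t>\Phi(x)$ such that $G\in H^t$ near $x$;
\item[(ii)] for all $k$ and all $\omega\in\Omega$, with norms taken over $B$,
\[
\|L_k\Delta_jG\|_{(j)}+\|\nabla(\omega(V_j))\|_{(j)}+2^j\|\omega(V_j)\|_{(j)}\le C\tilde I_j .
\]
\end{enumerate}
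Then $G\in H^t$ near every point at which $\Phi>t$.
\end{proposition}

\begin{proof}
It suffices to show that $I_j$ is bounded. By (i) and the compactness of the support of $G$, the sequence $2^{j\Phi}\Delta_jG$ is bounded in $L^2(\R^m\setminus B')$. Let $\chi\in C_c^\infty(B)$ equal $1$ on $B'$, and apply \eqref{e:carleman} to $\chi V_j$ with $\tau=j\log2$. The terms in which $\chi$ or $\mathsf M$ is differentiated are $O(I_j)$, so (ii) gives $j\|\chi V_j\|_{(j)}^2\le C\tilde I_j^2$. Therefore
\[
I_j\le C+Cj^{-1/2}\tilde I_j\qquad\text{for large } j.
\]
Since $G$ has finite order, $I_j\le C\varrho^j$ for some $\varrho\ge1$. As $j^{-1/2}\to0$, the numbers $I_j^*=\max_{i\le j}I_i$ satisfy $I_j^*\le C'+\frac12\varrho^{-3}I^*_{j+3}$ for all $j$. Iteration gives $I^*_j\le2C'+2^{-\nu}C\varrho^j$ for every $\nu$, and hence $I_j^*\le2C'$.
\end{proof}

\section{A division theorem}\label{sec:division}

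We shall use the following simple case of \cite[Proposition~4]{FL}.

\begin{lemma}\label{lem:real}
Let $\mu$ be smooth and real with $d\mu\ne0$, and let $v$ be locally integrable. If $\mu v$ is smooth, so is $v$.
\end{lemma}

\begin{proof}
Since $1/\mu$ is not integrable near any zero of $\mu$, the function $\mu v$ vanishes on $\{\mu=0\}$. So it is a smooth multiple of $\mu$.
\end{proof}

A condition on the wavefront set allows us to divide without any integrability, provided there are two relatively prime divisors.

\begin{proposition}\label{prop:coprime}
Let $v$ be a distribution near $0\in\R^m$, and suppose that there is a vector $e$ with $\xi(e)\ne0$ for all $(0,\xi)\in\WF(v)$. Let $\lambda_1,\lambda_2$ be smooth functions with relatively prime Taylor series at $0$. If $\lambda_1v$ and $\lambda_2v$ are smooth, then $v$ is smooth near $0$.
\end{proposition}

\begin{proof}
We may assume that $\lambda_1(0)=\lambda_2(0)=0$, so that neither function is flat. The condition on $e$ is open. We can therefore choose linear coordinates $(t,y)$ such that $e=\partial_t$ and $\lambda_1(t,0)$ is not flat. By Malgrange's preparation and division theorems \cite[Section~7.5]{Ho}, $\lambda_1$ is a unit times a monic polynomial $P$ in $t$ with $P(t,0)$ a power of $t$, and $\lambda_2$ is congruent modulo $P$ to a polynomial $r$ in $t$. The coefficients are smooth functions of $y$.

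The resultant $R(y)$ of $P$ and $r$ lies in the ideal $(\lambda_1,\lambda_2)$, so $Rv$ is smooth. Up to sign, the Taylor series of $R$ is the determinant of multiplication by $\hat\lambda_2$ on the free $\C[[y]]$-module $\C[[t,y]]/(\hat\lambda_1)$, where the hats denote Taylor series. This map is injective, and so $R$ is not flat at $0$.

After cutting off $v$, we may assume that $Rv\in C_c^\infty$ and that the Fourier transform of $v$ decreases rapidly in a cone $|\eta|\ge C|\tau|$, where $(\tau,\eta)$ is dual to $(t,y)$. Write $v=\sum v_j$, using a Littlewood--Paley decomposition in $t$ alone. Then the $v_j$ are smooth, and each of their derivatives is bounded by a power of $2^j$. Call a sequence negligible if each of its derivatives is $O(2^{-j\nu})$ near $0$ for every $\nu$, on a neighbourhood independent of $\nu$. Since $R$ does not depend on $t$, the sequence $Rv_j$ is negligible. If $gv_j$ is negligible for a smooth function $g$, then the identity
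\[
\bigl((\partial g)v_j\bigr)^2=(\partial g)\bigl(v_j\,\partial(gv_j)-(gv_j)\,\partial v_j\bigr)
\]
and interpolation show that $(\partial g)v_j$ is negligible. Some derivative of $R$ is nonzero at $0$. Hence $v_j$ is negligible, and $v$ is smooth near $0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Near $p$ the components of $X$ belong to some $H^\sigma_{\rm loc}$. Put $f=\theta^a(X)$. By \eqref{e:cr}, $L_j^kf=(\Lie_j^k\theta^a)(X)\in H^\sigma_{\rm loc}$ for all $j$ and $k$. Since $f$ is real, the same holds for $\bar L_j^kf$. Proposition~\ref{prop:separate} shows that $f$ is smooth near $p$, and Lemma~\ref{lem:FL} gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Since $\bcrb_q$ is finite dimensional, the first assertion says that $K$ is $\ell$-concave for every $\ell$. Statements (a) and (b) then follow from Lemmas~\ref{lem:formal} and~\ref{lem:concave}.

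Suppose that $K$ is not $\ell$-concave at $q\in K$, and take $U$ and $\phi$ from Proposition~\ref{prop:carleman}. Choose balls $B'\Subset B\Subset U$ centered at $q$, and let $2\epsilon$ be the square of the radius of $B'$. Let $\chi\in C_c^\infty(U)$ equal $1$ near $\overline B$. We apply Proposition~\ref{prop:gain} with
\[
G=\chi X,\qquad V_j=\Delta_jG,\qquad \Phi=A(\phi+\epsilon),\quad A>0 .
\]

At singular points of $G$ outside $B'$ we have $\phi\le-2\epsilon$, and so $\Phi\le-A\epsilon$. Since $G$ has finite order, (i) holds for all large $A$.

To check (ii), we may cut off all coefficients outside $U$. By \eqref{e:system}, $L_kG-B_kG$ vanishes near $\overline B$, and $\omega(G)$ is smooth for $\omega\in E_\ell$ by Lemma~\ref{lem:FL}. Up to terms which, with their derivatives, are $O(2^{-j\nu})$ on $B$ for every $\nu$, we thus have
\[
L_k\Delta_jG=[L_k,\Delta_j]G+\Delta_j(B_kG),\qquad
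\omega(V_j)=\omega(\Delta_jG)-\Delta_j(\omega(G)).
\]
So (ii) follows from Lemma~\ref{lem:comm}.

We conclude that $G\in H^{A\epsilon/2}_{\rm loc}$ on the set $\{\phi>-\epsilon/2\}$. This neighbourhood of $q$ does not depend on $A$. Hence $X$ is smooth near $q$, contrary to $q\in K$.
\end{proof}

Theorem~\ref{thm:main} is now immediate. The $\theta^a(X)$ are smooth near $p$, by Theorem~\ref{thm:type} in the first case and by Lemma~\ref{lem:FL} in the second. By Theorem~\ref{thm:sing}(a), $p$ is not in the singular support of $X$. \qed

\section{Proof of the further statements in Section~\ref{sec:intro}}\label{sec:further}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Write the formal submanifold at $p$ in normal coordinates as $w=Q(z,\bar z,\bar w)$. The identity $Q(z,\bar z,0)\equiv0$ excludes both finite type and essential finiteness. It is equivalent to infinite type if $d=1$, and to the failure of essential finiteness if $n=1$; see \cite{BER}. So in (a) and (b) the structure has both properties, and Theorem~\ref{thm:main} applies.

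In (c), applying $X$ to the coordinates of $\C^N$ gives CR distributions, so $X$ extends microlocally near $p$ by Tumanov's theorem. We use Theorem~\ref{thm:main} or Theorem~\ref{thm:sing}(b). In the latter case, minimality excludes a complex curve through $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
(a) Suppose that $p$ lies in the singular support $K$. By Lemma~\ref{lem:FL} and Theorem~\ref{thm:sing}(b), $K$ contains a complex curve through $p$. As $\dim M=3$, this curve is given on a small ball by $s=0$, with $s$ real and $ds\ne0$. A multiplier which is not flat at $p$ can be written there as $s^\nu\psi$, where $\psi$ is nonzero at some point of the curve. Near that point $s^\nu X$ is smooth, and so is $X$ by Lemma~\ref{lem:real}. This is impossible, since the point belongs to $K$.

(b) Let $v$ be a component of $X$. By Lemma~\ref{lem:FL}, $\lambda_1\mu v$ and $\lambda_2\mu v$ are smooth. Since $X$ extends microlocally, there is a vector on which all covectors of $\WF(v)$ over $p$ are positive. Proposition~\ref{prop:coprime} shows that $\mu v$ is smooth near $p$. We remove the factors of $\mu$ one at a time by Lemma~\ref{lem:real}. Only this last step uses local integrability.
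\end{proof}

For Theorem~\ref{thm:maps} we need two results of Bony and Meyer \cite{Bo2,Me}.
\begin{enumerate}
\item[(P1)] If $g\in H^t(\R^m)$ is real and vector valued, $t>m/2$, and $\Psi$ is smooth, then $\Psi(g)-\Psi(0)-\pi_{\Psi'(g)}g\in H^{2t-m/2}$.
\item[(P2)] If $b$ is in the H\"older class $C^\varrho$, with $\varrho>0$ not an integer, and $g\in H^t$, then $\pi_bg$ is microlocally in $H^{t+\varrho}$ outside $\WF(g)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Take $\ell=1$ if $n=1$, and otherwise take $\ell$ from Lemma~\ref{lem:formal}. Put $k=2\ell+m+1$, and let $h=(h_1,\dots,h_N)$ be a CR diffeomorphism of class $C^k$. By Tumanov's theorem we may shrink $M$ so that $\WF(h)\cap\WF(\bar h)=\emptyset$. We shall show that the singular support $K$ of $h$ is $\ell$-concave. Then $p\notin K$ by Lemmas~\ref{lem:formal} and~\ref{lem:concave}, as before.

\emph{Step 1: the forms in $E_\ell$.} Choose commuting $L_j$, and let $\rho=(\rho_1,\dots,\rho_d)$ be a defining function of $M'$, extended smoothly to $\C^N$. The $dh_i$ form a basis of $T'M$ with $\Lie_j\,dh_i=0$. The components of $i\rho_Z(h)\,dh$ form a basis of $T^0M$ of class $C^{k-1}$. By the Leibniz rule, every $\omega\in E_\ell$ can be written as
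\begin{equation}\label{e:forms}
\omega=\sum_{|\alpha|\le\ell}b_\alpha F_\alpha\,dh,\qquad F_\alpha=L^\alpha(\rho_Z(h)),
\end{equation}
with row vectors $b_\alpha$ of class $C^{k-1-\ell}$, and in particular of class $C^1$.

\emph{Step 2: a gain of two derivatives.} Let $\sigma\ge k-\frac14$ and let $B$ be a ball. Suppose that $G=\chi h\in H^\sigma$, where $\chi$ is a cutoff function equal to $1$ near $\overline B$. We claim that, for a suitable extension of $F_\alpha$ from a neighbourhood of $\overline B$,
\begin{equation}\label{e:para}
\pi_{F_\alpha}G\in H^{\sigma+2}\quad\text{near }\overline B,\qquad|\alpha|\le\ell .
\end{equation}
Since $h$ is CR, the chain rule gives
\[
0=L^\alpha(\rho(h))=\Psi_\alpha\bigl(h,(L^\beta\bar h)_{1\le|\beta|\le\ell}\bigr),\qquad
\Psi_\alpha(Z,\eta)=\sum_\gamma\partial_{\bar Z}^\gamma\rho(Z)\,p_{\alpha\gamma}(\eta),
\]
where the $p_{\alpha\gamma}$ are holomorphic polynomials independent of $\rho$. The same formula applied to $\rho_Z$ shows that $\partial_Z\Psi_\alpha$, evaluated at the same argument, equals $F_\alpha$. Put $g=(G,(L^\beta\bar G)_\beta)\in H^{\sigma-\ell}$, and extend $F_\alpha$ as $\partial_Z\Psi_\alpha(g)$.

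Our choice of $k$ and the inequality $m\ge3$ give $\sigma-2\ell-m/2>2$. So (P1) yields
\[
\pi_{F_\alpha}G+\sum_{0\le |\beta|\le\ell}\pi_{F_{\alpha\beta}}L^\beta\bar G\in H^{\sigma+2}\quad\text{near }\overline B,
\]
where the $F_{\alpha\beta}$ are the derivatives of $\Psi_\alpha$ in $\bar Z$ and $\eta$ at $g$. By the Sobolev embedding theorem all coefficients are in $C^\varrho$ for some $\varrho>\ell+2$. By (P2), the sum over $\beta$ is microlocally in $H^{\sigma+2}$ outside $\WF(\bar G)$, and the first term is so outside $\WF(G)$. These two sets are disjoint, which proves \eqref{e:para}.

\emph{Step 3: the maximum principle.} Suppose that $K$ is not $\ell$-concave at $q\in K$. Take $U$ and $\phi$ from Proposition~\ref{prop:carleman}, and let $2\epsilon$ be the square of the radius of $U$. Let $\mathsf s(x)\in[k,\infty]$ be the supremum of all $\sigma$ such that $h\in H^\sigma$ near $x$. This function is lower semicontinuous. We claim that
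\begin{equation}\label{e:claim}
\mathsf s\ge A(\phi+\epsilon)\quad\text{on }U\text{ for every }A>0 .
\end{equation}
This implies that $h$ is smooth near $q$, which is the desired contradiction.

At each point of $\partial U$, either $\mathsf s=\infty$ or $\phi+\epsilon<0$. So if \eqref{e:claim} fails, then $\mathsf s-A(\phi+\epsilon)$ attains a negative minimum over $\overline U$ at some $q'\in U$. For small $\eta>0$,
\[
\Phi_0=\mathsf s(q')+A\bigl(\phi-\phi(q')-\eta|x-q'|^2\bigr)
\]
is a Carleman weight on $U$, and $\Phi_0<\mathsf s$ on $\overline U\setminus\{q'\}$. Put $\sigma=\mathsf s(q')-\frac14$. Choose balls $B'\Subset B\Subset B''\Subset U$ centered at $q'$, so small that $h\in H^\sigma(B'')$ and $\Phi_0\le\sigma+\frac12$ on $B''$. Then choose $0<\delta<\frac12$ such that $\Phi=\Phi_0+\delta<\mathsf s$ on $\overline{B''}\setminus B'$. We modify $\Phi$ outside $U$ so that it is bounded together with its gradient.

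Let $G=\chi h$, where $\chi\in C_c^\infty(B'')$ equals $1$ near $\overline B$, and define $V_j$ by $dh(V_j)=\Delta_jG$. Condition (i) of Proposition~\ref{prop:gain} holds by the choice of $\delta$. Since $L_iG=0$ near $\overline B$, Lemma~\ref{lem:comm} gives the bound for $L_i\Delta_jG$ in (ii). By \eqref{e:forms},
\[
\omega(V_j)=\sum_\alpha b_\alpha\bigl(F_\alpha\Delta_jG-\Delta_j\pi_{F_\alpha}G\bigr)+\sum_\alpha b_\alpha\Delta_j\pi_{F_\alpha}G .
\]
The first sum satisfies the bounds in (ii) by Lemma~\ref{lem:comm}. The second does so by \eqref{e:para}, because $\Phi\le\sigma+1$ on $B$. Proposition~\ref{prop:gain} now gives $h\in H^{\mathsf s(q')+\delta/2}$ near $q'$. This contradicts the definition of $\mathsf s(q')$ and proves \eqref{e:claim}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Use coordinates $(z,w,t)\in\C^n\times\C\times\C^{d-1}$. Put $\nu=2l+3$ and
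\[
(\kappa,y)=\begin{cases}(w,\,z_1)&\text{if }n\ge2,\\ (w+it_1^2,\,t_1)&\text{if }n=1,\ d\ge2,\end{cases}
\qquad F=\kappa z_n-y^\nu .
\]
Let $M$ be given near $0$ by
\[
\rho:=-\imag w+\sum_{j<n}|z_j|^2+|F|^2=0,\qquad\imag t=0 .
\]
If $d=1$, then $n\ge2$. In this case $M$ is pseudoconvex and its Levi form at $0$ is nonzero, so it is of finite type near $0$.

We first find a multiplier. The forms $dt_a$ and $i\partial\rho$ are characteristic. For $L_j=\partial_{\bar z_j}-(\rho_{\bar z_j}/\rho_{\bar w})\partial_{\bar w}$ we have
\[
\Lie_j\partial\rho=dz_j+(L_j\bar F)\,dF\quad(j<n),\qquad
\Lie_n\partial\rho=(L_n\bar F)\,dF,\qquad
L_n\bar F=\bar\kappa\,(1-F\bar z_n/\rho_{\bar w}).
\]
Since $F_{z_n}=\kappa$, the determinant of these $N$ forms is a unit times $|\kappa|^2$. Thus $|\kappa|^2$ is a multiplier, and it is not flat at $0$.

On $M$ we have $\imag\kappa\ge|y|^2$, and the zero set of $\kappa$ is a submanifold of codimension at least two. The derivatives of order $j\le l$ of $g=y^\nu/\kappa$ are $O(|\kappa|^{\nu/2-1-j})$. So $g$ extends by zero to a CR function of class $C^l$. It is not smooth near $0$, since $\kappa$ does not divide $y^\nu$ in the ring $\C[[z,w,t,\bar z]]$ of Taylor series on $M$. Put
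\[
X=2\real\Bigl(i(z_n-g)\frac{\partial}{\partial z_n}\Bigr).
\]
Then $XF=iF$, and $X$ annihilates all coordinates other than $z_n$. Hence $X$ is tangent to $M$. Its holomorphic components are CR functions, so it is an infinitesimal CR automorphism. It is of class $C^l$ and not smooth near $0$.

Finally, $g=-iy^\nu\int_0^\infty e^{i\tau\kappa}\,d\tau$ as an oscillatory integral. By \cite[Theorem~8.1.9]{Ho}, $\WF(g)$ is contained in the set of all $(x,\tau\,d\kappa(x))$ with $\kappa(x)=0$ and $\tau>0$. At these points $d\kappa$ is a nonzero characteristic covector. So $X$ extends microlocally.
\end{proof}

\begin{remark}\label{rem:def}
In \cite{FL}, CR-regularity is worded as the existence of a multiplier which is not flat at $p$ and whose zero set is a real hypersurface. In the example above, $(\real w)|\kappa|^2$ has both properties. Therefore \cite[Theorem~2]{FL} needs in addition that the order of vanishing be constant along the hypersurface. This is the hypothesis of the division theorem \cite[Proposition~4]{FL} on which its proof rests, and it is how we have read the definition.
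\end{remark}

\begin{remark}
The nonflat multiplier in Theorem~\ref{thm:div}(a) cannot be dispensed with, even if $M$ is strictly pseudoconvex on a dense open set. For $\imag w\ge0$ put $g=w^{l+1/2}$ and $F=\exp(-(-iw)^{-1/2})(z-g)$. The function $F$ is smooth up to the boundary and flat along $w=0$. Hence $\imag w=|F|^2$ defines a smooth hypersurface near $0\in\C^2$, which is strictly pseudoconvex where $w\ne0$. As above, $2\real(i(z-g)\partial_z)$ is an infinitesimal CR automorphism of class $C^l$ which is not smooth near $0$. It extends microlocally because $g$ is holomorphic on one side of the hypersurface.
\end{remark}

\end{document}
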